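# Local energy decay for the wave equation on spacetimes with several receding Kerr black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniform energy bounds and local energy decay for the linear wave equation on spacetimes containing any finite number of Kerr black holes that move apart. The masses, the subextremal spins and the distinct subluminal velocities are arbitrary. Near each black hole the metric need only converge slowly to Kerr, and it may carry radiation in the wave zone. The energy bound holds at every sufficiently high order, with no loss of derivatives and no weights on the data.

## 1. Introduction

The final state conjecture predicts that a generic asymptotically flat vacuum spacetime settles down to radiation plus finitely many Kerr black holes moving away from one another. Local energy estimates have so far been proved around a single black hole. Here we prove one around several.

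Section 1 states the result and explains the ideas. Section 2 treats the region away from the black holes, and Section 3 a neighborhood of one of them. Section 4 bounds the solution in terms of a lower order norm. Section 5 removes that norm and proves the theorem. Section 6 deals with radiating metrics.

### 1.1. Statement of the results and history

#### 1.1.1. Assumptions on the metric

Let $\eta=-dt^2+dx^2$. Fix distinct velocities $v_1,\dots,v_N$ and a number $\bar v$ with $\max|v_j|<\bar v<1$. Let $(t_j,x_j)$ be inertial coordinates, with the same origin and time orientation, in which the line $x=v_jt$ is $x_j=0$. In these coordinates let $g_j$ be a Kerr metric with $|a_j|<M_j$, in ingoing Kerr–Schild form (see Section 3.1). The spin axes are arbitrary.

Let $r_j$ be the radial function of $g_j$ and $r_j^+$ its horizon radius. Fix $r_j^e\in(M_j,r_j^+)$. We work on
$$\mathcal M=\{t\ge t_*,\ r_j\ge r_j^e\text{ for all }j\},$$
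with slices $\Sigma_t$, and we write
$$d_j=|x_j|\approx|x-v_jt|,\qquad d=\min_j d_j,\qquad T_j=\partial_t+v_j\cdot\nabla_x .$$
The field $T_j$ is Killing for $g_j$. We consider smooth metrics
$$g=\eta+\sum_{j=1}^N(g_j-\eta)+h .$$
For some $0<\delta\le\frac12$ we assume
$$|h|\lesssim t^{-\delta},\qquad |\partial^\alpha h|\lesssim t^{-\delta}\min(d,t)^{-1-\delta}\quad(|\alpha|\ge1).\tag{1.1}$$
Near the black holes we assume that, for every $\rho$ and $\alpha$,
$$|\partial^\alpha h|\lesssim_\rho t^{-1/2-\delta},\qquad |\partial^\alpha T_jh|\lesssim_\rho t^{-1-\delta}\qquad\text{when }d_j\le\rho.\tag{1.2}$$
These are the rates under which Lindblad and Tohaneanu [LT] obtain bounded energy for one slowly rotating black hole. The constants need not be small.

In the wave zone $\mathcal W=\{\bar vt\le|x|\le2t\}$ we allow an alternative to (1.1), modeled on the one in [LT], which admits transversal radiation of size $1/t$. Put $H=g^{-1}-\eta^{-1}$, $q=t-|x|$ and $A^{qq}=A^{\mu\nu}\partial_\mu q\,\partial_\nu q$. The alternative is
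$$\begin{gathered}|\partial^\alpha H|+\frac{|H|}{\langle q\rangle}\lesssim t^{-\frac12-\delta}\langle q\rangle^{-\frac12},\qquad |(\partial^\alpha H)^{qq}|+\frac{|H^{qq}|}{\langle q\rangle}\lesssim t^{-1-\delta}\qquad(|\alpha|\ge1),\\ |\partial^\alpha ZH|\lesssim t^{-\delta}\qquad(|\alpha|\ge0),\end{gathered}\tag{1.3}$$
where $Z$ is the scaling field or a Lorentz generator.

For large $t_*$ the metric is Lorentzian, and the slices $\Sigma_t$ and boundaries $r_j=r_j^e$ are spacelike. No boundary condition is needed.

#### 1.1.2. The local energy decay estimate

Define
$$E_k[u](t)=\|\partial^{\le k}\partial u\|_{L^2(\Sigma_t)}^2,\qquad \|u\|_{LE}=\sup_{R\ge1}R^{-1/2}\|u\|_{L^2(d\le R)} .$$
Unless a slice is indicated, $L^2$ and $H^s$ norms are spacetime norms. The $LE$ norm follows all the black holes at once.

**Theorem 1.1.** *Assume (1.2). Assume (1.1) outside $\mathcal W$, and either (1.1) or (1.3) in $\mathcal W$. Let $s\ge2$. For every sufficiently large integer $k$ there are $t_*$, $R$ and $C$ with the following property. If $t_0\ge t_*$ and $u$ solves $\Box_gu=0$ with smooth data of bounded support on $\Sigma_{t_0}$, then on $\{t\ge t_0\}$*
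$$\sup_tE_k[u](t)+\|1_{d\ge R}\,\partial^{\le k}\partial u\|_{LE}^2+\|\partial^{\le s-1}\partial u\|_{LE}^2+\|d^{-1}u\|_{LE}^2\le C\,E_k[u](t_0).\tag{1.4}$$

By density the estimate extends to data of finite energy, and by Duhamel's formula to sources in $L^1_tH^k_x$. Sobolev embedding shows that $u$ is uniformly bounded, and that $u$ tends to zero uniformly on each set $\{d\le\rho\}$ as $t\to\infty$.

**Remark 1.2.** The case $h=0$ is the superposed Kerr–Schild metric of numerical relativity [MHS]. The class also contains black holes on orbits $x=v_jt+z_j(t)$ with $|z_j^{(n)}|\lesssim t^{-n}\log t$, as expected for gravitational scattering. Indeed, subtracting $z_j(t)$ from $x$ in a narrow cone around the $j$-th line straightens the orbit and produces an $h$ satisfying (1.1) and (1.2).

**Remark 1.3.** Some loss of derivatives in the local energy near the black holes is forced by trapping [Sb]. We do not optimize this loss or the lower bound on $k$, and we do not treat $k=0$. We do not assume that $g$ solves the Einstein equations, nor do we construct solutions in this class.

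#### 1.1.3. The history

For one black hole, local energy decay was proved in [DR1], [MMTT] for Schwarzschild, in [TT], [AB] for small angular momentum, and in [DRS] for all $|a|<M$; see these papers for earlier work. Metrics that converge slowly to a slowly rotating Kerr metric were treated in [LT]. Dynamical perturbations in the full subextremal range were treated in [MaS], [DHRT2], [H2]. The nonlinear stability of subextremal Kerr is the subject of the recent works [H3], [Sz].

For several centers, the closest results concern charge transfer models. These are moving potentials on a flat background, studied in [RSS] for the Schrödinger equation, in [Ch] for the wave equation and in [CJ] for Klein–Gordon. Such models have no trapping, horizons or superradiance, and their interactions are of short range and lower order. The problem of constructing spacetimes with several receding black holes is discussed in [AK]. We know of no earlier boundedness or decay theorem for waves on such a spacetime.

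### 1.2. The heuristics

A wave can travel from one black hole to another arbitrarily many times. Applying the estimate for one black hole on each dyadic time interval costs a constant each time, so at best it gives polynomial growth. Three mechanisms prevent this growth.

#### 1.2.1. The Doppler shift

Let $V=\partial_t+t^{-1}x\cdot\nabla_x$. Along a Minkowski light ray, the energy measured by $V$ decays like $1/t$. On the line $x=v_jt$ we have $V=T_j$. Thus one vector field measures the energy conserved by each black hole, and it detects the loss suffered in passing between them.

#### 1.2.2. Superradiance at high frequency

The $T_j$ energy is not positive in the ergoregion. However, where it is small compared with the frequency, the momentum dual to $r_j$ in ingoing coordinates is strictly decreasing. That part of phase space can therefore be controlled without any information from far away.

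#### 1.2.3. Superradiance at bounded frequency

A wave of bounded frequency can be amplified by a fixed factor. The Doppler shift does not compensate for this when the relative velocities are small. But the amplification involves essentially finitely many angular modes, while the waves emitted by the other black holes arrive from only $N-1$ directions. Finitely many modes cannot concentrate in a small solid angle.

### 1.3. The proof

The first two mechanisms give a top order estimate with a lower order error (Proposition 4.2). The third shows that the error is small (Proposition 5.1).

Combining a top order estimate with a lossy estimate on exact Kerr is the scheme of [DHRT1], [DHRT2], [MaS]. Proposition 3.2 uses a microlocal red-shift argument in the spirit of [V], and it reflects the separation of superradiance from trapping exploited in [DRS]. The multiplier in Lemma 2.2(a) is a bounded version of those in [DR2]. Step 3 of Proposition 4.2 is related to the exterior estimate of [MST]. Decomposing a wave according to its source is standard for charge transfer models, and the third mechanism resembles the non-focusing argument for conic diffraction [MW], [BW].

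Throughout, $\sigma=\delta/2$. Functions are real, except in Fourier and microlocal arguments. The time $t_*$ is always chosen last and as large as needed. Until Section 6 we assume (1.1) everywhere.

## 2. Local energy estimates away from the black holes

### 2.1. The energy momentum tensor

Let $|du|_g^2=g^{\alpha\beta}\partial_\alpha u\,\partial_\beta u$ and $Q[u]=du\otimes du-\frac12|du|_g^2\,g$. For a vector field $X$ put $\pi_X=-\mathcal L_Xg^{-1}$. Given also a function $\mu$, the current $J=Q[u](X,\cdot)+\mu u\,du-\frac12u^2d\mu$ satisfies
$$\operatorname{div}J=\Box_gu\,(Xu+\mu u)+\tfrac12\pi_X^{\alpha\beta}Q_{\alpha\beta}+\mu|du|_g^2-\tfrac12u^2\,\Box_g\mu .\tag{2.1}$$

We freely use Hardy's inequality $\|u/d\|_{L^2(\Sigma_t)}\lesssim\|\nabla_xu\|_{L^2(\Sigma_t)}$. We also use the usual energy inequality on time intervals of bounded length, localized when necessary by finite speed of propagation.

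### 2.2. Removing the black holes

Fix a smooth cutoff $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\beta_R=1-\sum_j\chi_0(d_j/R),\qquad g^R=\eta+\beta_{R/2}\,(g-\eta).$$
Thus $g^R$ is defined for all $x\in\mathbb R^3$, and $g^R=g$ for $d\ge R$. We have $|\partial^\alpha(g_j-\eta)|\lesssim d_j^{-1-|\alpha|}$. Hence, with
$$\varepsilon_R=R^{-1/2}+t_*^{-\sigma},\qquad \mathfrak w=t^{-1-\sigma}+\langle d\rangle^{-1-\sigma},$$
condition (1.1) gives, uniformly in $R$,
$$|g^R-\eta|\lesssim\varepsilon_R,\qquad \langle d\rangle^{-1}|g^R-\eta|+|\partial^\alpha g^R|\lesssim\varepsilon_R\mathfrak w\quad(|\alpha|\ge1).\tag{2.2}$$

On a time interval $[t_0,t_1]$ define
$$\|u\|_{Y^k}=\sup E_k^{1/2}+\|\partial^{\le k}\partial u\|_{LE}+\|\langle d\rangle^{-1}u\|_{LE},\qquad \|F\|_{LE^*}=\sum_{\rho\text{ dyadic}}\rho^{1/2}\|F\|_{L^2(\langle d\rangle\sim\rho)} .$$
Then
$$\int\mathfrak w\,\big(|\partial u|^2+\langle d\rangle^{-2}u^2\big)\lesssim\|u\|_{Y^0}^2,\qquad \|\mathfrak w\,\partial u\|_{L^1L^2+LE^*}\lesssim\|u\|_{Y^0}.\tag{2.3}$$

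**Proposition 2.1.** *If $R$ is large in terms of $k$, then smooth functions of bounded support on $[t_0,t_1]\times\mathbb R^3$ satisfy, uniformly in $R$, $t_0$ and $t_1$,*
$$\|u\|_{Y^k}\lesssim E_k[u](t_0)^{1/2}+\|\partial^{\le k}\Box_{g^R}u\|_{L^1L^2+LE^*}.$$

*Proof.* We use the multiplier of [MS] in each rest frame. For $\rho\ge1$ put $f=d_j/(d_j+\rho)$, $X=f\partial_{d_j}$ and $\mu=f/d_j$. For the metric $\eta$, the last three terms in (2.1) add up to
$$\frac{f'}2\big(|\partial_{t_j}u|^2+|\partial_{d_j}u|^2\big)+\Big(\frac f{d_j}-\frac{f'}2\Big)|\nabla_{\rm ang}u|^2+\frac{\rho\,u^2}{d_j(d_j+\rho)^3}.$$
This is nonnegative, and it dominates $\rho^{-1}|\partial u|^2+\rho^{-3}u^2$ on $\{d_j\le\rho\}$. The boundary terms on $\Sigma_t$ are bounded by $E_0$, which we estimate with the multiplier $\partial_t$.

By (2.2) and (2.3), replacing $\eta$ by $g^R$ in these identities produces errors $O(\varepsilon_R)\|u\|_{Y^0}^2$. Taking the supremum over $\rho$ and $j$ proves the case $k=0$. For $|\alpha|\le k$ we have $|[\Box_{g^R},\partial^\alpha]u|\lesssim\varepsilon_R\mathfrak w\,|\partial^{\le k}\partial u|$, and this is absorbed using (2.3). ∎

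Outside $\{|x|\le\bar vt\}$ the speed of propagation is at most $1+Ct^{-\delta}$. Hence a forward solution for $g$ or $g^R$ whose source lies in $\{|x|\le\bar vt\}$ is supported in
$$|x|\le t+Ct^{1-\delta}\le2t.\tag{2.4}$$

### 2.3. The wave emitted by one black hole

Let $L_j=\partial_{t_j}+\partial_{d_j}$. For $i\ne j$, let $\nu_{ji}$ be the unit vector in the direction of the velocity of the $i$-th line, as seen in the $j$-th rest frame. The next lemma says that a wave emitted near one black hole is nearly outgoing there, and is nearly a plane wave when it reaches another.

**Lemma 2.2.** *Let $R$ be large and $\rho\ge R$. Let $w$ be the forward solution of $\Box_{g^R}w=F$, where $F$ is smooth and supported in $\{R\le d_i\le2R,\ t\ge t_0\}$. Put $\mathcal F=\|\partial^{\le1}F\|_{LE^*}$. Then, uniformly in $R$ and $\rho$:*

*(a)* $\quad\rho^{-1}\|(L_i+d_i^{-1})w\|_{L^2(d_i\le\rho)}^2\lesssim(R/\rho+\varepsilon_R)\,\mathcal F^2$;

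*(b)* $\quad\rho^{-1/2}\|\nu_{ji}\times\nabla_{x_j}\partial w\|_{L^2(d_j\le\rho)}\lesssim(\varepsilon_R+\rho/t_*)\,\mathcal F\quad$ *for $j\ne i$.*

*Proof.* By Proposition 2.1, $\|w\|_{Y^1}\lesssim\mathcal F$.

(a) Put $\psi=d_iw$, $f=d_i/(d_i+\rho)$ and $J=d_i^{-2}Q[\psi](fL_i,\cdot)$. For the metric $\eta$,
$$\operatorname{div}J=\Box_\eta w\,\frac f{d_i}L_i\psi+\frac1{2d_i^2}\Big(f'|L_i\psi|^2+\Big(\frac{2f}{d_i}-f'\Big)|\nabla_{\rm ang}\psi|^2\Big).$$
Here $2f/d_i\ge f'$. The flux through the final slice is nonnegative, because $L_i$ is future directed and null. Passing to $g^R$ produces errors $O(\varepsilon_R)\|w\|_{Y^0}^2$, as before. On the support of $F$ we have $f\lesssim R/\rho$, so the source contributes $O(R/\rho)\mathcal F^2$. This proves (a).

(b) Let $\Omega$ be a component of $x_i\times\nabla_{x_i}$. It commutes with $\Box_\eta$, so (2.2) and (2.4) give
$$|\Box_{g^R}\Omega w|\lesssim R|\partial F|+\varepsilon_R\,t\,\mathfrak w\,|\partial^{\le1}\partial w| .$$
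Let $I_n=[2^nt_0,2^{n+1}t_0]$, and let $c_n$ be $(2^nt_0)^{-1}$ times the $L^1L^2+LE^*$ norm of the right side on $I_n$. We have
$$\|\langle d\rangle^{-1-\sigma}G\|_{LE^*}\lesssim\|\langle d\rangle^{-(1+\sigma)/2}G\|_{L^2}\lesssim\|G\|_{LE},$$
and the middle norm is square summable over the $I_n$. The other two contributions to $c_n$ decay geometrically in $n$. Hence $\sum c_n^2\lesssim(\varepsilon_R+R/t_*)^2\mathcal F^2$.

Proposition 2.1 gives $\|t^{-1}\partial\Omega w\|_{LE(I_n)}\lesssim\sum_{n'\le n}2^{n'-n}c_{n'}$. Squaring and summing in $n$,
$$\rho^{-1/2}\|t^{-1}\partial\Omega w\|_{L^2(d_j\le\rho)}\lesssim(\varepsilon_R+R/t_*)\,\mathcal F .$$
On the $j$-th line the three fields $t^{-1}\Omega$ span the plane that is $\eta$-orthogonal to both $T_i$ and $T_j$. The components of $\nu_{ji}\times\nabla_{x_j}$ lie in this plane. So on $\{d_j\le\rho\}$ they are bounded combinations of the fields $t^{-1}\Omega$, up to $O(\rho/t)\partial$. Since $[\partial,\Omega]=O(1)\partial$, part (b) follows. ∎

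## 3. Estimates near one black hole

### 3.1. The setup

In this section we fix $j$, drop it from most of the notation, and write $g_K=g_j$. Ingoing Kerr coordinates are given by
$$v=t_j+r,\qquad x_j^1+ix_j^2=(r+ia)e^{i\varphi}\sin\theta,\qquad x_j^3=r\cos\theta .$$
With $\varrho^2=r^2+a^2\cos^2\theta$ and $\Delta=r^2-2Mr+a^2$,
$$g_K=\eta+\frac{2Mr}{\varrho^2}(dv-a\sin^2\theta\,d\varphi)^2,$$
$$\varrho^2\Box_{g_K}=\partial_r\Delta\partial_r+2\big((r^2+a^2)\partial_v+a\partial_\varphi\big)\partial_r+2r\partial_v+\Delta_{\mathbb S^2}+2a\partial_v\partial_\varphi+a^2\sin^2\theta\,\partial_v^2 .\tag{3.1}$$
The field $U=\partial_v=\partial_{t_j}$ is a positive multiple of $T$. Since $g_K\ge\eta$, the coordinate $t$ is a time function for $g_K$. On each set $\{d\le\rho\}$, the difference $g-g_K$ satisfies the bounds (1.2).

We quote two results about exact Kerr. Let $G$ be the forward solution operator of $\Box_{g_K}$ on $\{r\ge r^e\}$.

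**Theorem 3.1.** *Let $|a|<M$.*

*(a) For every $s$ there is $s'$ such that, for every $\rho$ and every smooth $f$ with compact support in $\{d\le\rho\}$,*
$$\|Gf\|_{H^s(d\le\rho)}\le C_\rho\|f\|_{H^{s'}} .$$

*(b) For real $\omega\ne0$ there is no nontrivial separated solution of frequency $\omega$ that is smooth across the future event horizon and purely outgoing at infinity.*

Part (b) is [SR, Theorem 1.6]. For (a), a homogeneous solution with compactly supported data is $O(t^{-3})$ on spatially bounded subsets of $\{r\ge M\}$, together with any given number of derivatives. The constant is bounded by a Sobolev norm of the data, whose order depends only on that number of derivatives. See [H1, Theorem 1.2 and the remarks following it], and also [DRS, Corollary 3.1]. Duhamel's formula and Young's inequality in time give (a).

### 3.2. Coercivity of the Killing energy

Let $p$ be the principal symbol $g_K^{\alpha\beta}\xi_\alpha\xi_\beta$, and let $\mathcal C^+$ be the future directed half of its characteristic set. Put
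$$\mathsf e=-\xi(U),\qquad \zeta=\xi(\partial_r),\qquad \kappa_0=\frac{r^e-M}{2r^e}\in\big(0,\tfrac14\big),\qquad \mathcal B_\kappa=\mathcal C^+\cap\{\mathsf e\le\kappa\zeta\}.$$

We have $g_K(U,U)=-1+2Mr/\varrho^2$, $g_K(U,\partial_r)=1$ and $g_K(\partial_r,\partial_r)=0$. Hence $-\partial_r$ is future directed and null, and $U-2\partial_r$ is future directed and timelike. So is $U+\kappa_0\partial_r$ for $r\ge4M$. It follows that, on $\mathcal C^+$ and for bounded $r$,
$$\zeta\ge0,\qquad \mathsf e+2\zeta\approx|\xi| .$$
It also follows that $\mathcal B_\kappa\subset\{r\le4M\}$ for $0<\kappa<\kappa_0$, and that $\zeta\approx|\xi|$ on $\mathcal B_\kappa$.

Let $H_p$ be the Hamilton vector field of $p$. By (3.1), on $\mathcal B_\kappa$,
$$H_p\mathsf e=0,\qquad H_p\zeta=-2\varrho^{-2}\zeta\big((r-M)\zeta-2r\mathsf e\big)\le-c_\kappa|\xi|^2 .\tag{3.2}$$

**Proposition 3.2.** *Let $l\ge1$, and let $n$ be one of $-\nabla t$, $\nabla r$, $T$, with gradients taken for $g$. Let $K\subset\{r>r^e\}$ be a $T$-invariant, spatially compact set on which the corresponding Kerr vector field is timelike. Let $\phi$ have bounded derivatives and support in $K\cap\{t\le t_1\}$. If $w$ is smooth, vanishes for $t\le t_0$ and solves $\Box_gw=F$, then*
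$$c\|\phi w\|_{H^{l+1}}^2\le\int\phi^2Q[T^lw](T,n)\,dV_g+C\Big(\|F\|_{H^l}^2+\|w\|_{H^l(\operatorname{supp}\phi)}^2+\|w\|_{H^1(r\le5M,\ t\le t_1+1)}^2\Big).$$
*The constants do not depend on $t_0$ or $t_1$.*

*Proof.* We use spacetime pseudodifferential operators with symbol bounds uniform in $t$ and kernels supported close to the diagonal.

*Step 1.* Fix $0<\kappa<\kappa'<\kappa_0$, $r^e<r''<r'<r^+$ and $t'<t''$. For $s\ge1$ set
$$b=\zeta^{s-1/2}\,\psi(\mathsf e/\zeta)\,\chi(r)\,\tau(t)$$
near $\mathcal C^+$, and cut it off to a small conic neighborhood of $\mathcal C^+$. The three cutoffs are monotone:

- $\psi$ decreases from $1$ to $0$ on $[\kappa,\kappa']$;
- $\chi$ increases from $0$ to $1$ on $[r'',r']$;
- $\tau$ decreases from $1$ to $0$ on $[t',t'']$.

On $\mathcal C^+$ we have $H_pt>0$, and $H_pr<0$ when $r<r^+$. On the support of $\psi'$ we have $\mathsf e>0$, so $H_p(\mathsf e/\zeta)>0$ by (3.2). These inequalities, and the inequality in (3.2), are strict on sets that are compact modulo $T$ and dilations. They therefore persist near $\mathcal C^+$ for the symbol $p_g$ of $\Box_g$. Thus, near $\mathcal C^+$,
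$$H_{p_g}(b^2)\le-c|\xi|\,b^2 .$$

Let $A$ be a quantization of $b$. The operator $\Box_g$ is symmetric with respect to $dV_g$, so
$$|\langle[\Box_g,A^*A]w,w\rangle|\le2|\langle AF,Aw\rangle|\lesssim\|F\|_{H^{s-1}}\|Aw\|_{H^{1/2}} .$$
Apply the sharp Gårding inequality to the left side, and use the elliptic estimate away from $\mathcal C^+$. We obtain
$$\|Aw\|_{H^{1/2}}\lesssim\|F\|_{H^{s-1}}+\|\tilde Bw\|_{H^{s-1/2}}+\|w\|_{H^1(r\le5M,\ t\le t_1+1)},$$
provided $t''<t_1+1$. Here $\tilde B$ has order zero and is elliptic on the support of $b$.

The term $\tilde Bw$ is estimated in the same way, with $s-\frac12$ in place of $s$ and slightly larger cutoffs. Starting from $s=l+1$, after $2l$ steps we reach $H^1$. The other half of the characteristic set is treated by symmetry. Consequently
$$\|B(\phi w)\|_{H^{l+1}}\lesssim\|F\|_{H^l}+\|w\|_{H^1(r\le5M,\ t\le t_1+1)}\tag{3.3}$$
for an operator $B$ of order zero that is elliptic on $\pm\mathcal B_{\kappa_0/2}$ over $K$.

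*Step 2.* The quadratic form $\int Q[T^lz](T,n)\,dV_g$ has principal symbol
$$\xi(T)^{2l}\big(\xi(T)\xi(n)-\tfrac12g(T,n)\,p_g\big).$$
On $\mathcal C^+\setminus\mathcal B_{\kappa_0/2}$ we have $\mathsf e\gtrsim|\xi|$, so the Kerr version of this symbol is $\gtrsim|\xi|^{2l+2}$ there. Add large multiples of $|\xi|^{2l-2}p_g^2$ and of $|\xi|^{2l+2}$ times the squared modulus of the symbol of $B$. The sum is $\gtrsim|\xi|^{2l+2}$ over $K$.

Gårding's inequality for $z=\phi w$ gives
$$c\|z\|_{H^{l+1}}^2\le\int Q[T^lz](T,n)\,dV_g+C\big(\|\Box_gz\|_{H^{l-1}}^2+\|Bz\|_{H^{l+1}}^2+\|z\|_{H^l}^2\big).$$
Terms in which a derivative falls on $\phi$ are bounded using $\|w\|_{H^l(\operatorname{supp}\phi)}$ and absorbed by Cauchy–Schwarz. The proposition follows from (3.3). ∎

Inside the horizon we use an elementary estimate.

**Lemma 3.3.** *Let $r^e<r'<r''<r^+$, and let $w$ be as above. On $[t_0,t_1]$,*
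$$\|w\|_{H^{l+1}(r\le r')}\lesssim\|w\|_{H^{l+1}(r'\le r\le r'')}+\|F\|_{H^l}.$$

*Proof.* Apply (2.1) to $\partial^{\le l}w$ with $\mu=0$ and $X=-e^{\gamma r}\chi(r)\nabla t$. Here $\chi=1$ for $r\le r'$ and $\chi=0$ for $r\ge r''$. The field $\nabla r$ is future directed and timelike. So for large $\gamma$ the term $\gamma e^{\gamma r}\chi\,Q(-\nabla t,\nabla r)$ dominates all bulk terms in $\{r\le r'\}$. The boundary terms have the good sign. Finally, $w$ itself is recovered by integrating in $r$. ∎

### 3.3. Incoming radiation

Fix $R_1>r^+$ and unit vectors $\nu_1,\dots,\nu_n$. Put $\mathcal N=\{r\le R_1\}$ and $A_\rho=\{\rho\le r\le2\rho\}$, and write $\nabla=\nabla_{x_j}$.

**Lemma 3.4.** *For every $\epsilon>0$ there are $\rho_0\ge R_1$ and $C_\epsilon$ such that the following holds for all large $\rho$. Suppose $z\in H^2(\mathbb R\times\{r^e\le r\le2\rho\})$ solves $\Box_{g_K}z=0$, and $z=z_0+\dots+z_n$ on $A_\rho$ with $z_i\in H^2$. Then*
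$$\begin{aligned}\|\partial z\|_{L^2(\mathcal N)}\le{}&\epsilon\Big(\|z\|_{H^2(\mathcal N)}+\rho_0^{-3/2}\|z\|_{L^2(A_{\rho_0})}+\rho^{-1/2}\sum_{i\ge0}\|\partial z_i\|_{L^2(A_\rho)}\Big)\\&+C_\epsilon\,\rho^{-1/2}\Big(\|(L+d^{-1})z_0\|_{L^2(A_\rho)}+\sum_{i\ge1}\|\nu_i\times\nabla Uz_i\|_{L^2(A_\rho)}\Big).\end{aligned}\tag{3.4}$$

*Proof.* Take the Fourier transform in $t_j$, with time dependence $e^{-i\omega t_j}$. By Plancherel's theorem it suffices to estimate $\hat z(\omega)$ for almost every $\omega$.

Let $\mathsf S=\mathsf S_{\omega m\ell}$, $|m|\le\ell$, be the normalized eigenfunctions of $-\Delta_{\mathbb S^2}+a^2\omega^2\sin^2\theta$ with angular dependence $e^{im\varphi}$. Their eigenvalues satisfy $\lambda\ge\ell(\ell+1)$. By (3.1),
$$\hat z=\sum_{m,\ell}c_{m\ell}\Phi_{\omega m\ell},\qquad \Phi=e^{-i\omega r}y(r)\,\mathsf S,$$
where
$$(\Delta y')'+2i\big(am-\omega(r^2+a^2)\big)y'-(2i\omega r+\lambda-2a\omega m)\,y=0 .\tag{3.5}$$
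The exponents of (3.5) at $r^+$ are $0$ and a purely imaginary number. The second solution, which is logarithmic when the exponents coincide, is not in $H^1$ on either side of $r^+$. So we may take $y$ to be the analytic solution with $y(r^+)=1$. It depends continuously on $\omega$, as do $\lambda$ and $\mathsf S$.

*Step 1: large frequencies.* The range $|\omega|\ge\omega_1$ contributes at most $C\omega_1^{-1}\|z\|_{H^2(\mathcal N)}$ to the left side of (3.4). In the range $|\omega|\le\omega_1$, the modes with $\ell>\ell_1$ contribute at most $C(\omega_1)\ell_1^{-1}\|z\|_{H^2(\mathcal N)}$. Choose $\omega_1$ and then $\ell_1$ large. Finitely many pairs $(m,\ell)$ remain, so it suffices to treat one of them, with $\epsilon$ replaced by a smaller number $\epsilon'$.

*Step 2: small frequencies.* Let $\omega=0$. If $\ell=0$, then $\Phi$ is constant. If $\ell\ge1$, the exponents of (3.5) at infinity are $\ell$ and $-\ell-1$, and we claim that $y$ grows like $r^\ell$.

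Indeed, the quantity $\operatorname{Im}(\bar y\Delta y')+am|y|^2$ is constant, and it equals $am$ at $r^+$. If $y$ decayed, we would have $am=0$. Multiplying (3.5) by $\bar y$ and integrating over $(r^+,\infty)$ would then give $y=0$.

In both cases, for all large $\rho_0$,
$$\|\partial(e^{-i\omega t_j}\Phi)\|_{L^2_x(\mathcal N)}<\epsilon'\rho_0^{-3/2}\|\Phi\|_{L^2_x(A_{\rho_0})}$$
at $\omega=0$. Fix such a $\rho_0$ for all the remaining pairs. By continuity the inequality holds for $|\omega|\le\omega_0$, for some $\omega_0>0$. By orthogonality on spheres, this range is bounded by the second term on the right of (3.4).

*Step 3: the range $\omega_0\le|\omega|\le\omega_1$.* The mode contributes at most $C|c_{m\ell}|$. At infinity, uniformly in $\omega$,
$$ry=A_{\rm in}(\omega)+A_{\rm out}(\omega)e^{2i\omega(r+2M\log r)}+O(1/r),$$
with continuous coefficients. By Theorem 3.1(b), $|A_{\rm in}|$ is bounded below.

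Choose $\chi\in C_c^\infty(1,2)$ with integral $1$. The outgoing term oscillates, so
$$\int\hat z\,\rho^{-1}\chi(r/\rho)\,r^{-1}e^{i\omega r}\,\overline{\mathsf S}\ r^2\,dr\,d\mathbb S^2=c_{m\ell}\big(A_{\rm in}+O(1/\rho)\big).$$
For large $\rho$ we conclude that
$$|c_{m\ell}|\lesssim\sum_{i\ge0}\Big|\int\hat z_i\,e^{i\omega r}\Psi\,dx_j\Big|,$$
where $\Psi$ is supported in $A_\rho$ and satisfies $|\Psi|+\rho|\nabla\Psi|\lesssim\rho^{-2}$. We also have $\nabla r=\hat x+O(1/\rho)$ on $A_\rho$, where $\hat x=x_j/|x_j|$.

For $i=0$, note that $(\partial_d+i\omega)e^{i\omega r}=(2i\omega+O(1/\rho))e^{i\omega r}$, and that $L$ acts on $\hat z_0$ as $\partial_d-i\omega$. An integration by parts bounds the integral by
$$C\rho^{-1/2}\big(\|(\partial_d-i\omega+d^{-1})\hat z_0\|+\rho^{-1}\|\hat z_0\|\big),$$
with norms in $L^2_x(A_\rho)$.

For $i\ge1$, split $\Psi$ with a smooth angular cutoff to two small caps around $\pm\nu_i$. The caps contribute at most $\epsilon''\rho^{-1/2}\|\hat z_i\|$, where $\epsilon''$ is as small as we please. Away from the caps, the vector field
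$$|\nu_i\times\hat x|^{-2}(\nu_i\times\hat x)\cdot(\nu_i\times\nabla)$$
maps $r$ to $1+O(1/\rho)$. Integrating by parts with it bounds the rest by
$$C(\epsilon'')\,\rho^{-1/2}\big(\|\nu_i\times\nabla\hat z_i\|+\rho^{-1}\|\hat z_i\|\big).$$

In this frequency range we may replace $\hat z_i$ by $\widehat{Uz_i}$ at the cost of a factor $\omega_0^{-1}$. Choosing first $\epsilon''$ small and then $\rho$ large proves (3.4). ∎

## 4. The top order estimate

### 4.1. Reduction to a localized source

Fix $k\ge1$ and a large $R_0$, so that in particular Proposition 2.1 holds up to order $k$ for $R\ge R_0$. For $l\geq 0$ put
$$R_l=16^lR_0,\qquad r_{j,l}=r_j^e+2^{-l-1}(r_j^+-r_j^e).$$
On a time interval $I$ define
$$\begin{aligned}\|w\|_{X^l(I)}={}&\sup E_l^{1/2}+\|\partial w\|_{LE}+\|d^{-1}w\|_{LE}\\&+\|1_{d\ge R_l}\partial^{\le l}\partial w\|_{LE}+\sum_j\|w\|_{H^{l+1}(r_j\le r_{j,l})},\\ \mathcal K(I)={}&\|\partial w\|_{L^2(d\le4R_0)} .\end{aligned}$$

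**Lemma 4.1.** *Let $u$ be as in Theorem 1.1. There is a smooth $w$, vanishing for $t\le t_0$, such that $F=\Box_gw$ satisfies*
$$\operatorname{supp}F\subset\{d\le3R_k\}\cap\big(\{d\ge R_k\}\cup\{t\le t_0+1\}\big),\tag{4.1}$$
*and, on $[t_0,\infty)$,*
$$\|F\|_{H^k}+\|u-w\|_{X^k}+\|u-w\|_{H^{k+1}(d\le R_k)}\lesssim E_k[u](t_0)^{1/2}.$$

*Proof.* Put $R=R_k$. Let $u^\flat$ solve $\Box_{g^R}u^\flat=0$ with the Cauchy data of $\beta_Ru$ at time $t_0$. Proposition 2.1 gives $\|u^\flat\|_{Y^k}\lesssim E_k[u](t_0)^{1/2}$. By finite speed of propagation, $u^\flat=u$ for $d\ge3R$ and $t\le t_0+1$.

Let $\vartheta(t)$ vanish for $t\le t_0+\frac13$ and equal $1$ for $t\ge t_0+\frac23$. Set $w=\vartheta\,(u-\beta_Ru^\flat)$. Then
$$F=[\Box_g,\vartheta](u-\beta_Ru^\flat)-\vartheta\,[\Box_g,\beta_R]u^\flat .$$
All the claims follow from the bound on $u^\flat$ and the energy inequality on $[t_0,t_0+1]$. ∎

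From now on $w$ and $F$ are as in this lemma, and $\|F\|$ means $\|F\|_{H^k}$. Note that $w$ satisfies (2.4).

### 4.2. The estimate

**Proposition 4.2.** *Uniformly in $t_1\ge t_0$,*
$$\|w\|_{X^k[t_0,t_1]}\lesssim\|F\|+\mathcal K[t_0,t_1].$$

*Proof.* **Step 0: the lowest order.** Let $\bar w_j(t)$ be the average of $w(t,\cdot)$ against a fixed bump function of $x_j$ supported in $\{R_0\le d_j\le2R_0\}$. Its first and second derivatives are the averages of $T_jw$ and $T_j^2w$. Use the equation to express $T_j^2w$, and integrate by parts in $x$. Together with Poincaré's inequality this gives
$$\|\bar w_j'\|_{L^2}+\|\bar w_j''\|_{L^2}+\|w-\bar w_j\|_{L^2(d_j\le4R_0)}\lesssim\mathcal K+\|F\| .$$

Put $\beta=\beta_{R_0}$. Define $\tilde w=\beta(w-\bar w_j)+\bar w_j$ for $d_j\le2R_0$, and $\tilde w=w$ elsewhere. Near the $j$-th black hole, with $\Box=\Box_{g^{R_0}}$,
$$\Box\tilde w=\beta F+[\Box,\beta](w-\bar w_j)+(1-\beta)\Box\bar w_j .$$
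Proposition 2.1 gives $\|\tilde w\|_{Y^0}\lesssim\mathcal K+\|F\|$. This also bounds $\|\bar w_j\|_{L^2}$, since $\tilde w=w$ for $2R_0\le d\le4R_0$. The energy in $\{d\le2R_0\}$ at time $t$ is bounded by the local energy inequality on $[t-1,t]$. Hence
$$\|w\|_{X^0}\lesssim\mathcal K+\|F\| .$$

Now let $1\le l\le k$. It suffices to prove
$$\|w\|_{X^l}^2\lesssim\mathcal R:=t_*^{-\sigma}\|w\|_{X^l}^2+\|F\|\,\|w\|_{X^l}+\|F\|^2+\|w\|_{X^{l-1}}^2\tag{4.2}$$
on $[t_0,t_1]$. By the energy inequality, extending this interval to $[t_0,t_1+4]$ changes $\mathcal R$ by at most a bounded factor.

**Step 1: commutation.** Put $\beta=\beta_{R_l}$ and $n=-\nabla t$. Define
$$V=T_j+\beta\,\frac{x-v_jt}t\cdot\nabla_x\quad\text{for }d_j\le2R_l,\qquad V=\partial_t+\frac xt\cdot\nabla_x\quad\text{for }d\ge2R_l .$$
Let
$$\mathfrak w_l=t^{-1-\sigma}+t^{-\sigma}d^{-1-\sigma}1_{d\ge R_l},\qquad\text{so that}\qquad\int\mathfrak w_l\,|\partial^{\le l}\partial w|^2\lesssim t_*^{-\sigma}\|w\|_{X^l}^2 .$$
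We claim that on $\{|x|\le2t\}$
$$\pi_V=\frac\beta t\big(2g^{-1}+n\otimes V+V\otimes n\big)+O(\mathfrak w_l),\tag{4.3}$$
and that all derivatives of the error are also $O(\mathfrak w_l)$. We check this in three regions.

- For $d\ge2R_l$ the error is exactly $-V(g^{\alpha\beta})$. Since $T_jg_j=0$, we have $V(g_j-\eta)=O(t^{-1}d_j^{-1})$. The term $Vh$ is bounded by (1.1).
- For $d\le R_l$ we have $V=T_j$, and the error is $O(t^{-1-\delta})$ by (1.2).
- For $R_l\le d\le2R_l$ the error is $O(1/t)$.

The commutator $[\Box_g,V]$ is $\pi_V^{\alpha\beta}\nabla_\alpha\nabla_\beta$ plus a first order operator with coefficients $O(\nabla\pi_V)$. Hence
$$\Box_gVz=\Big(V+\frac{2\beta}t\Big)\Box_gz+\frac{2\beta}t\,nVz+O(\mathfrak w_l)\,\partial^{\le1}\partial z .$$
By induction, $W=V^lw$ satisfies
$$\Box_gW=\frac{2l\beta}t\,nW+O\big(\mathfrak w_l\,|\partial^{\le l}\partial w|+|\partial^{\le l}F|\big).\tag{4.4}$$

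**Step 2: the energy identity.** Apply (2.1) to $W$ with $X=V$ and $\mu=(l+1)\beta/t$. We have $\operatorname{tr}Q=-|dW|_g^2$. Since $g(n,V)=-1$, we also have $nW\,VW=Q(n,V)-\frac12|dW|_g^2$. By (4.3) and (4.4), the multiples of $|dW|_g^2$ cancel, and
$$\operatorname{div}J=(2l+1)\frac\beta t\,Q[W](n,V)+O\big(\mathfrak w_l|\partial^{\le l}\partial w|^2+|\partial^{\le l}F|\,|\partial^{\le l}\partial w|\big).$$
By (4.1), the error terms integrate to $O(\mathcal R)$.

Fix $t_2\le t_1$. Let $\tau(t)$ be a translate of a fixed cutoff, decreasing strictly from $1$ to $0$ on $[t_2,t_2+3]$. Let $\chi_j(r_j)$ increase strictly from $0$ to $1$ on $[r_{j,l+1},r_{j,l-1}]$, and put $\chi=\prod\chi_j$. We choose these cutoffs so that $\tau$, $-\tau'$, $\chi_j$ and $\chi_j'$ have smooth square roots. Integrating $\operatorname{div}(\tau\chi J)$ gives
$$\int|\tau'|\chi\,Q[W](V,n)+\sum_j\int\tau\chi_j'\,Q[W](V,\nabla r_j)+(2l+1)\int\frac{\tau\beta}t\,Q[W](V,n)\le C\mathcal R .\tag{4.5}$$

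The field $V$ is uniformly timelike on $\{d\ge R_0,\ |x|\le\bar vt\}$, so $Q[W](V,n)\gtrsim|\partial W|^2$ there. For $|x|\ge\bar vt$, the support property (2.4) gives
$$Q[W](V,n)\ge\tfrac12\Big(1-\frac{|x|}t\Big)|\partial W|^2-Ct^{-\delta}|\partial W|^2\ge-Ct^{-\delta}|\partial W|^2 .$$
So that region costs only $O(\mathcal R)$.

Split the first integral in (4.5) using $1=\phi_0^2+\phi_\infty^2$, where $\phi_0=1$ for $d\le R_l/2$ and $\phi_0=0$ for $d\ge R_l$. Apply Proposition 3.2 to the $\phi_0$ part and to the second term. In both, $V=T_j$. The lower order terms lie either in a time slab of bounded length or in $\{r_j\le r_{j,l-1}\}$, so they are bounded by $\|w\|_{X^{l-1}}^2$. We obtain
$$\int\Big(|\tau'|\chi\phi_0^2+\sum_j\tau\chi_j'\Big)|\partial^{\le l}\partial w|^2+\int_{|x|\le\bar vt}\Big(|\tau'|\phi_\infty^2+\frac{\tau\beta}t\Big)|\partial W|^2\lesssim\mathcal R .\tag{4.6}$$

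**Step 3: a Morawetz estimate outside each black hole.** Choose $c>0$ so that the cones $\{d_j\le2ct\}$ are disjoint and contained in $\{|x|\le\bar vt\}$, and so that $d=d_j$ on the $j$-th cone. Let
$$f(d_j)=\exp\big(-\sigma^{-1}(d_j-R_{l-1})^{-\sigma}\big)\quad\text{for }d_j>R_{l-1},$$
and $f=0$ otherwise. Then $f'\ge d_j^{-1-\sigma}f$. Take
$$X=\chi_0(d_j/ct)\,f\,\nabla d_j,\qquad \mu=\tfrac12\operatorname{div}X-\tfrac14\chi_0(d_j/ct)\,f\,d_j^{-1-\sigma},$$
with the gradient and divergence of $g$.

For $d_j\le ct$, the terms of (2.1) that are quadratic in $dW$ are
$$f'\,(\nabla d_j\cdot\nabla W)^2+f\,\nabla^2d_j(\nabla W,\nabla W)-\tfrac14f\,d_j^{-1-\sigma}|dW|_g^2 .$$
By (2.2),
$$\nabla^2d_j(\nabla W,\nabla W)=d_j^{-1}|\nabla_{\rm ang}W|^2+O(\varepsilon_{R_0})\,d_j^{-1-\sigma}|\partial W|^2 .$$
Hence the sum above is $\gtrsim f\,d_j^{-1-\sigma}|\partial W|^2$.

Multiply the current by $\tau$ and integrate. The remaining terms are all $O(\mathcal R)$:

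- Derivatives of $\chi_0(d_j/ct)$, and the first term of (4.4) multiplied by $XW$, give $O(\tau\beta/t)|\partial W|^2$. This is bounded by (4.6).
- The terms containing $\tau'$ are bounded by (4.6) and by $\sup E_{l-1}$.
- We have $|\Box_g\mu|\lesssim d_j^{-1-\sigma}$ and $|W|\lesssim|\partial^{\le l-1}\partial w|$. So the term $W^2\Box_g\mu$ is bounded by $\|w\|_{X^{l-1}}^2$.
- Since $|\mu|\lesssim d_j^{-1}$, the other terms coming from (4.4) are of the two kinds already estimated in Step 2.

On $\{d_j\le R_l\}$ we have $W=T_j^lw$. Therefore
$$\int_{2R_{l-1}\le d_j\le R_l}\tau\,|\partial T_j^lw|^2\lesssim\mathcal R .$$

**Step 4: conclusion.** Take $t_2=t_1$. By the last estimate and Proposition 3.2 with $n=T_j$,
$$\|w\|_{H^{l+1}(4R_{l-1}\le d\le8R_{l-1})}^2\lesssim\mathcal R$$
on $[t_0,t_1]$. Apply Proposition 2.1 to $\beta_Rw$ with $R=4R_{l-1}$. This bounds the energy and the $LE$ norm of order $l$ on $\{d\ge8R_{l-1}\}=\{d\ge R_l/2\}$. Next, (4.6) and Lemma 3.3 bound $\|w\|_{H^{l+1}(r_j\le r_{j,l})}^2$.

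Finally, for $t\le t_1$ use (4.6) with $t_2=t-2$. It bounds $\partial^{\le l}\partial w$ in $L^2$ on the remaining part of the slab $[t-1,t]$. Thus $\int_{t-1}^tE_l\lesssim\mathcal R$, and the energy inequality gives $E_l(t)\lesssim\mathcal R$. This proves (4.2). ∎

## 5. The lower order term and the proof of the main theorem

Let $s'$ be given by Theorem 3.1(a), for the $s\ge2$ of Theorem 1.1 and all $N$ Kerr metrics. From now on $k\ge\max(s',s)+1$. Let $G_j$ be the forward solution operator of $g_j$. By (1.2), on any time interval in $[t_*,\infty)$,
$$\|(\Box_{g_j}-\Box_g)w\|_{H^{k-1}(d_j\le\rho)}\le C_\rho\,t_*^{-\delta}\sup E_k^{1/2}.\tag{5.1}$$

### 5.1. Smallness of the lower order term

Given $\Lambda\ge1$, let $\tau(t)$ equal $1$ for $t\le t_1$ and $0$ for $t\ge t_1+\Lambda$, with $|\tau^{(n)}|\lesssim\Lambda^{-n}$. Put $\mathcal X=\|w\|_{X^k[t_0,t_1+\Lambda]}$.

Terms in which a derivative falls on $\tau$ are small. By Hardy's inequality, their $H^{k-1}$ norm on $\{d\le\rho\}$ is at most $C_\rho\Lambda^{-1/2}\mathcal X$.

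Apply Theorem 3.1(a) to $\chi_0(d_j/R_k)\tau w$. The commutator with the spatial cutoff is supported where $\mathcal X$ controls all derivatives up to order $k+1$. Using (5.1) we get, uniformly in $\Lambda$,
$$\|\tau w\|_{H^s(d\le R_k)}\lesssim\mathcal X+\|F\| .\tag{5.2}$$

**Proposition 5.1.** *For every $\epsilon>0$ there are $\Lambda$ and $C_\epsilon$ such that, for large $t_*$ and all $t_1\ge t_0$,*
$$\mathcal K[t_0,t_1]\le\epsilon\,\|w\|_{X^k[t_0,t_1+\Lambda]}+C_\epsilon\|F\| .$$

*Proof.* Let $R\ge4R_k$ and $\rho\ge4R$. By (4.1),
$$\Box_{g^R}(\beta_Rw)=\sum_iF_i,$$
where $F_i$ is the part of $[\Box_g,\beta_R]w$ supported in $\{R\le d_i\le2R\}$. We have $\|\partial^{\le1}F_i\|_{LE^*}\lesssim\mathcal X$, uniformly in $R$. Let $w_i$ be the forward solution of $\Box_{g^R}w_i=F_i$. Then
$$\beta_Rw=\sum_iw_i,\qquad \|w_i\|_{Y^1}\lesssim\mathcal X .$$

Fix $j$ and put $f=\chi_0(d_j/3\rho)\,\Box_{g_j}(\tau w)$. By (5.1) and Theorem 3.1(a),
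$$\|G_jf\|_{H^2(d_j\le6\rho)}\lesssim_\rho\mathcal E:=\|F\|+(\Lambda^{-1/2}+t_*^{-\sigma})\,\mathcal X .$$
The function $z=\tau w-G_jf$ solves $\Box_{g_j}z=0$ in $\{r_j\le2\rho\}$ for all times, and it lies in $H^2$ there. On $A_\rho$ it decomposes as
$$z=(\tau w_j-G_jf)+\sum_{i\ne j}\tau w_i .$$

Apply Lemma 3.4 with $R_1=4R_0$, with $z_0=\tau w_j-G_jf$, and with the directions $\nu_{ji}$. By (5.2) and the $LE$ bounds for $w$ and $w_i$, the first bracket in (3.4) is at most $C\mathcal X+C_\rho\mathcal E$. Here $C$ is independent of $\epsilon$, $\rho_0$, $R$, $\rho$ and $\Lambda$. By Lemma 2.2, the second bracket multiplied by $\rho^{-1/2}$ is at most
$$C(R/\rho+\varepsilon_R)^{1/2}\mathcal X+C_\rho\mathcal E .$$
Summing over $j$, we find
$$\mathcal K[t_0,t_1]\le C\epsilon\,\mathcal X+C_\epsilon(R/\rho+\varepsilon_R)^{1/2}\mathcal X+C_{\epsilon,\rho}\,\mathcal E .$$
Choose $R$, $\rho$, $\Lambda$ and $t_*$ large, in this order, and then rename $\epsilon$. ∎

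### 5.2. Intervals of fixed length

The right side in Proposition 5.1 involves a longer time interval than the left. The next lemma closes this gap.

**Lemma 5.2.** *There is $C_*$, independent of $\Lambda\ge1$, such that for $t_*$ large in terms of $\Lambda$ every solution as in Theorem 1.1 satisfies*
$$\|u\|_{X^k[t_0,t_0+\Lambda]}\le C_*E_k[u](t_0)^{1/2}.$$

*Proof.* For $t\le t_0+\Lambda+1$, the function $w$ of Lemma 4.1 is supported in $\{d\le3R_k+C\Lambda\}$. For large $t_*$ this set has $N$ separate components. Let $\tau(t)$ be a cutoff decreasing from $1$ to $0$ on $[t_0+\Lambda,t_0+\Lambda+1]$. On the $j$-th component and for $t\le t_0+\Lambda$, causality gives
$$w=G_j(\tau F)+G_j\big(\tau(\Box_{g_j}-\Box_g)w\big).$$
The source $F$ is supported in $\{d\le3R_k\}$, whatever the value of $\Lambda$. So Theorem 3.1(a), (5.1) and the energy inequality give, on $[t_0,t_0+\Lambda]$,
$$\mathcal K\le C\|F\|+C_\Lambda t_*^{-\delta}\big(\|w\|_{X^k}+\|F\|\big),$$
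with $C$ independent of $\Lambda$. Insert this in Proposition 4.2, take $t_*$ large, and use Lemma 4.1. ∎

### 5.3. Proof of the main theorem

Write $\mathcal D=E_k[u](t_0)^{1/2}$ and $\mathcal X(t)=\|u\|_{X^k[t_0,t]}$. This is finite for finite $t$. Lemma 4.1 and Propositions 4.2 and 5.1 give
$$\mathcal X(t_1)\le C_\epsilon\mathcal D+C\epsilon\,\mathcal X(t_1+\Lambda),$$
with $C$ independent of $\epsilon$. Lemma 5.2, applied with initial time $t_1$, gives
$$\mathcal X(t_1+\Lambda)\le(1+C_*)\,\mathcal X(t_1).$$
Choose $\epsilon$ so that $C\epsilon(1+C_*)\le\frac12$. This determines $\Lambda$, and then $t_*$. We obtain $\mathcal X(t_1)\lesssim\mathcal D$ for all $t_1$.

By (5.2) and Lemma 4.1, we also have $\|u\|_{H^s(d\le R_k)}\lesssim\mathcal D$. This proves (1.4), with $R=R_k$, when (1.1) holds everywhere. ∎

## 6. Metrics with radiation in the wave zone

Now assume (1.3) in $\mathcal W$. We still have $|H|\lesssim t^{-\delta}$, and the derivatives of $H$ are bounded. So (2.4), the lower bound for $Q[W](V,n)$ and the energy inequality are unchanged. The bound on $\partial h$ in $\mathcal W$ was used in four places, which we revisit.

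Put $\bar\partial_\mu=\partial_\mu-\partial_\mu q\,\partial_t$. In $\mathcal W$ we have
$$|\partial^\alpha H|\lesssim\varpi:=t^{-1/2-\sigma}\langle q\rangle^{-(1+\sigma)/2}\quad(|\alpha|\ge1),\qquad |\bar\partial\partial^\alpha H|\lesssim t^{-1-\delta}\quad(|\alpha|\geq 0).$$
The second bound follows from $|\bar\partial z|\lesssim t^{-1}\sum|Zz|$ and the last condition in (1.3). The trace inequality $\int_{\mathbb S^2}|u(t,|x|\omega)|^2d\omega\lesssim|x|^{-1}E_0$ gives
$$\|\varpi u\|_{L^2(\Sigma_t\cap\mathcal W)}\lesssim t^{-\sigma}E_0^{1/2}.\tag{6.1}$$

### 6.1. Proposition 2.1

Add to the $Y^k$ norm the term
$$\|\langle q\rangle^{-(1+\sigma)/2}\,\bar\partial\,\partial^{\le k}u\|_{L^2(\mathcal W)} .$$
To control it we use Alinhac's ghost weight [Al]. Replace the multiplier $\partial_t$ by $\gamma(q)\partial_t$, where $\gamma\approx1$ and $\gamma'=-\langle q\rangle^{-1-\sigma}$. This produces the bulk term $\frac12|\gamma'||\bar\partial u|^2$, with an error
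$$O\big(|\gamma'|\,(|H^{qq}||\partial u|^2+|H||\bar\partial u||\partial u|)\big).$$
Outside $\mathcal W$ we have $|\gamma'|\lesssim t^{-1-\sigma}$, which is harmless.

For a symmetric tensor $A$,
$$A(du,du)=A^{qq}|\partial_tu|^2+O(|A||\bar\partial u||\partial u|).$$
We apply this to $A=\partial H$, and to $A=g^{-1}$ in the terms containing $|du|_g^2$. By (1.3), the errors in $\mathcal W$ that are quadratic in $\partial u$ are then bounded by
$$t^{-1-\sigma}|\partial u|^2+\varpi\,|\bar\partial u|\,|\partial u| .$$
The only new error containing $u$ itself is $O(t^{-2}\varpi u^2)$, and it is bounded using (6.1). All these terms integrate to $O(t_*^{-\sigma})\|u\|_{Y^0}^2$.

For the commutators, write $\Box_g=g^{\mu\nu}\partial_\mu\partial_\nu+b^\nu\partial_\nu$, where
$$b^\nu=\partial_\mu H^{\mu\nu}+g^{\mu\nu}\partial_\mu\log\sqrt{|g|}.$$
The quantity $(\partial^\alpha b^\nu)\partial_\nu q$ is a sum of $(\partial_t\partial^\alpha H)^{qq}$, terms of the form $\bar\partial\partial^\alpha H$, and quadratic terms. So it is $O(t^{-1-\delta})$. Hence, for $|\alpha|\le k$,
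$$|[\Box_g,\partial^\alpha]u|\lesssim t^{-1-\sigma}|\partial^{\le k}\partial u|+\varpi\,|\bar\partial\,\partial^{\le k}u|$$
in $\mathcal W$. The $L^1L^2$ norm of the right side is $O(t_*^{-\sigma})\|u\|_{Y^k}$. Thus Proposition 2.1 remains true.

### 6.2. Lemma 2.2(a)

In $\mathcal W$ the errors are bounded by
$$\big(|L_iH|+t^{-1}|H|\big)\big(|\partial w|+t^{-1}|w|\big)^2+t^{-1}|\partial H|\,|w|\,\big(|\partial w|+t^{-1}|w|\big).$$
The field $(t_i+d_i)L_i$ is the scaling field plus a bounded combination of boosts, and $t_i+d_i\gtrsim t$. Therefore $|L_iH|\lesssim t^{-1-\delta}$. The last term is bounded using (6.1). The total is $O(t_*^{-\sigma})\|w\|_{Y^0}^2$, as required.

### 6.3. Lemma 2.2(b)

The coefficients of $[\Box_g,\Omega]$ are bounded in terms of $\partial^{\le1}\mathcal L_\Omega H$. This is $O(t^{-\delta})$ by (1.3), hence $O(\varepsilon_Rt\,\mathfrak w)$ as before.

### 6.4. The commutation with $V$

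In $\mathcal W$, the field $tV$ is the scaling field. So the error $-VH$ in (4.3) is $O(t^{-1-\delta})$, together with its derivatives. Every other derivative of $H$ arising in (4.4) and in Step 2 of Proposition 4.2 comes with a factor $1/t$, and is therefore $O(\mathfrak w_l)$.

The remaining arguments take place in $\{|x|\le\bar vt\}$ and are unchanged. This completes the proof of Theorem 1.1. ∎
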